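\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}_s}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\bO}{\boldsymbol{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,{\rm d}}
\newcommand{\sing}{{\rm sing}}
\newcommand{\BMO}{{\rm BMO}}

\begin{document}

\title[Fractional harmonic maps: arbitrary targets and optimal bounds]{Partial regularity for fractional harmonic maps:\\ arbitrary targets and optimal bounds}
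\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stationary fractional harmonic maps of order $s\in(0,1)$ into an arbitrary closed manifold are smooth outside a small closed set. For $s\neq1/2$ our bounds on its dimension are optimal, even for minimizers. For minimizers into $\Sp^{d-1}$ we raise the known codimension of the singular set to $\min\{d,4\}$. We determine the optimal codimension for every $s$ when $d\leq4$ or $d\geq 59$. In the latter case it lies between $4$ and $7$ and depends on $s$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fractional harmonic maps go back to F. Da Lio and T. Rivi\`ere \cite{DR1,DR2}, who proved that $1/2$-harmonic maps from the line into a closed manifold are smooth. K. Mazowiecka and A. Schikorra \cite{MzS} gave another proof, based on a fractional div-curl lemma and a nonlocal gauge. In higher dimensions, harmonic extension turns the case $s=1/2$ into a free boundary problem for classical harmonic maps, and partial regularity follows for all targets \cite{Mo,MS}.

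For $s\neq1/2$ the extended problem is degenerate, and this route is not available. V.~Millot, M.~Pegon, and A.~Schikorra \cite{MPS} proved partial regularity for all $s$ when the target is a round sphere, using the conservation laws attached to its symmetries. Their theory has since been refined in several directions, including rectifiability of the singular set \cite{HXZ}, more general kernels \cite{KNS}, and estimates uniform as $s\to1$ \cite{BC}, always for spheres. For general targets, $s\ne 1/2$, and $n>2s$, the only result we know is due to V.~Millot, Y.~Sire, and H.~Yu \cite{MSY}: minimizers on an interval are H\"older continuous off a locally finite set. (The intrinsic maps of \cite{Ro} minimize a different energy.)

This article has two aims. The first is to remove the assumption on the target from \cite{MPS}. The second is to improve the estimate of \cite{MPS} for minimizers into spheres.

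Let $\cN\subset\R^d$ be a smooth compact submanifold without boundary, with nearest point projection $\pi_\cN$. For a bounded open set $\Omega\subset\R^n$, put
$$\E(u,\Omega):=\frac{\gamma_{n,s}}4\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\de x\de y,\qquad \gamma_{n,s}:=\frac{s4^s\,\Gamma(\frac n2+s)}{\pi^{n/2}\,\Gamma(1-s)},$$
and let $\widehat H^s(\Omega;\cN)$ be the set of measurable $u:\R^n\to\cN$ of finite energy. Such a map is {\sl weakly $s$-harmonic} if it is critical for the variations $\pi_\cN(u+t\xi)$, $\xi\in C_c^\infty(\Omega;\R^d)$. It is {\sl stationary} if it is also critical under composition with flows of vector fields compactly supported in $\Omega$. It is {\sl minimizing} if no $\cN$-valued modification on a compact subset of $\Omega$ has less energy. We write $\sing(u)$ for the set of points of $\Omega$ with no neighborhood on which $u$ is continuous. We say that $\sing(u)$ has {\sl codimension at least $m$} if it is empty when $n<m$, locally finite when $n=m$, and of Hausdorff dimension at most $n-m$ when $n>m$.

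\begin{theorem}\label{main1}
If $u\in\widehat H^s(\Omega;\cN)$ is weakly $s$-harmonic, then $u\in C^\infty(\Omega\setminus\sing(u))$. If $n=1$ and $s\geq1/2$, then $\sing(u)=\emptyset$.
\end{theorem}

\begin{theorem}\label{main2}
Let $n>2s$, and let $u\in\widehat H^s(\Omega;\cN)$ be a stationary weakly $s$-harmonic map. Then
\begin{enumerate}
\item for $s>1/2$, $\sing(u)$ has codimension at least $2$;
\item for $s=1/2$, $\mathcal H^{n-1}(\sing(u))=0$;
\item for $s<1/2$, $\sing(u)$ has codimension at least $1$.
\end{enumerate}
\end{theorem}

Item (2) is known \cite{MS} and is listed for completeness. For spheres, Theorem \ref{main2} is \cite[Theorem 1.2]{MPS}. For minimizers into spheres, \cite[Theorem 1.3]{MPS} gives codimension at least $2$ for every $s$. That statement does not extend to other targets.

\begin{theorem}\label{main3}
For every $s\in(0,1/2)$ and $n\geq1$ there is a smooth closed convex curve $\cN\subset\R^2$ such that $x\mapsto({\rm sgn}\,x_1,0)$ is a minimizing $s$-harmonic map into $\cN$ in every ball of $\R^n$.
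\end{theorem}

For spheres, on the other hand, the codimension $2$ can be improved. Let $n_*(s)$ be the least integer $n\geq2$ such that
\begin{equation}\label{nstar}
\frac{\Gamma(\frac12+s)\,\Gamma(\frac{n+1}2)}{\Gamma(\frac12)\,\Gamma(\frac{n+1}2-s)}\leq\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
By Lemma \ref{Anstar}, $4\leq n_*(s)\leq7$. Moreover $n_*(s)=4$ for $s\leq1/25$, $n_*(1/2)=6$, and $n_*(s)=7$ for $s$ near $1$.

\begin{theorem}\label{main4}
Let $s\in(0,1)$ and $d\geq2$.
\begin{enumerate}
\item The singular set of any minimizing $s$-harmonic map into $\Sp^{d-1}$ has codimension at least $\min\{d,4\}$.
\item If $d\geq n_*(s)+2+2/s$, it has codimension at least $n_*(s)$.
\item For every $n\geq m:=\min\{d,n_*(s)\}$, there is a map $\R^n\to\Sp^{d-1}$, minimizing in every ball, whose singular set contains a linear subspace of dimension $n-m$.
\end{enumerate}
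In particular, the optimal codimension equals $\min\{d,n_*(s)\}$ whenever $d\leq4$, or $d\geq59$, or $s\leq1/25$.
\end{theorem}

\begin{remark}
Theorem \ref{main3} and Theorem \ref{main4}(3) with $d=2$ show that items (1) and (3) of Theorem \ref{main2} are optimal, even among minimizers.
\end{remark}

\begin{remark}
For $s=1/2$ and $d\geq3$, V. Millot and M. Pegon \cite{MP} obtained codimension $3$, by classifying $1/2$-harmonic circles. It is asked in \cite[Remark 1.7]{MPS} whether this persists for $s\neq1/2$. Theorem \ref{main4} answers yes for all $s$, and for $d\geq4$ it also improves the case $s=1/2$.
\end{remark}

\begin{remark}
We expect $\min\{d,n_*(s)\}$ to be the optimal codimension in all cases. We have not proved this when $s>1/25$ and $5\leq d<n_*(s)+2+2/s$. In that range we only show that the optimal codimension lies between $4$ and $\min\{d,n_*(s)\}$. For classical harmonic maps the answer is $\min\{d,7\}$ when $d\geq3$, by work of R. Schoen and K. Uhlenbeck \cite{SU}, F.-H. Lin and C. Wang \cite{LW}, and X. Li \cite{Li}.
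\end{remark}

The main step towards Theorem \ref{main2} is a small energy regularity theorem. As in the classical theory \cite{Be,RS}, we change gauge and use the duality between $\mathcal H^1$ and BMO. The gauge is obtained by minimization, following \cite{He,Sc,MzS}, so it satisfies only an $H^s$ bound. In the nonlocal setting this produces error terms that are quadratic in the gauge and linear in $u$. Lemma \ref{cubic} bounds them by the BMO seminorm of $u$, and this closes the iteration. Compactness and dimension reduction then follow the scheme of \cite{MPS}.

Theorem \ref{main4} rests on a study of stable cones. We borrow two ideas from X. Li \cite{Li}: correcting the conformal fields of the target by Killing fields, and using target directions orthogonal to the first spherical harmonics of the cone. They suffice for item (2). Item (1) needs more, since for $\Sp^2$ the leading term of the resulting inequality vanishes, and for small $s$ its two sides agree to leading order. We exploit a quartic term that has no local counterpart, and we bound it from below by means of the conservation laws.

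\subsection*{Notation}
$D_r(x)$ is a ball of $\R^n$, $Q_r(x):=x+(-r,r)^n$, and $B_r^+(x)$ is the half ball of $\R^{n+1}_+$ centered at $(x,0)$. We write $f_x:=f(x)$, $\delta f:=f_x-f_y$, and
$$\sK:=\tfrac{\gamma_{n,s}}2|x-y|^{-n-2s},\quad {\rm d}\mu:=\sK\de x\de y,\quad \langle f,g\rangle_s:=\iint\delta f\cdot\delta g\de\mu,\quad [f]^2:=\langle f,f\rangle_s.$$
The seminorm $[f]_{H^s(Q)}$ is obtained by integrating over $Q\times Q$ only. The seminorm $[f]_{\BMO(Q)}$ is the supremum of the mean oscillations of $f$ over subcubes of $Q$. Constants $C$ depend on $n$, $s$, $\cN$, and fixed exponents. Results of \cite{MPS} are numbered as in the arXiv version.

\section{Fractional operators and compensation estimates}

\subsection{The Euler-Lagrange equation}
Let $\pi\in C_c^\infty(\R^d;\R^d)$ agree with $\pi_\cN$ near $\cN$. For $p\in\cN$, $\Pi(p):=D\pi(p)$ is the orthogonal projection onto the tangent space, and we put $\Pi^\perp:=I-\Pi$. Taylor's formula for $\pi$ gives a smooth field $\mathcal A$ of bilinear maps such that
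\begin{equation}\label{taylor}
\Pi^\perp(p)(p-q)=\mathcal A(p,q)[p-q,p-q]\qquad\forall p,q\in\cN.
\end{equation}
A map $u$ is weakly $s$-harmonic if and only if $\langle u,\Pi(u)\xi\rangle_s=0$ for all test functions $\xi$. Write $\Pi_x:=\Pi(u(x))$. By approximation, the equation then reads
\begin{equation}\label{EL}
\langle u,\xi\rangle_s=\iint\big(\Pi_x^\perp\delta u\cdot\xi_x-\Pi_y^\perp\delta u\cdot\xi_y\big)\de\mu=2\iint\Pi^\perp_x\delta u\cdot\xi_x\de\mu
\end{equation}
for all $\xi\in H^s\cap L^\infty$ compactly supported in $\Omega$. For spheres it becomes $(-\Delta)^su=\lambda u$, with $\lambda(x):=\int|\delta u|^2\sK\de y$.

The matrix $\bO(x,y):=\Pi_y\Pi_x-\Pi_x\Pi_y$ is antisymmetric, changes sign when $x$ and $y$ are exchanged, and satisfies $|\bO|\leq C|\delta u|$. By \eqref{taylor}, $\Pi_y\Pi_x^\perp\delta u=(\Pi_y-\Pi_x)\Pi^\perp_x\delta u=O(|\delta u|^3)$, and likewise with $x$ and $y$ exchanged. Hence
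\begin{equation}\label{Omega}
\bO\,\delta u=\Pi_x^\perp\delta u-\Pi_y^\perp\delta u+O(|\delta u|^3).
\end{equation}

\subsection{Two trilinear estimates}
The first is the fractional div-curl lemma.

\begin{theorem}[{\cite[Theorem 2.1]{MzS}}]\label{divcurl}
Let $F\in L^2(\mu)$ satisfy $\iint F\,\delta g\de\mu=0$ for all $g\in C_c^\infty(\R^n)$, and let $f\in H^s(\R^n)$. Then $x\mapsto\int F\,\delta f\,\sK\de y$ belongs to the Hardy space $\mathcal H^1(\R^n)$, with norm at most $C\|F\|_{L^2(\mu)}[f]$.
\end{theorem}

The second requires no cancellation.

\begin{lemma}\label{cubic}
With $Q=Q_2$, we have
$$\iint_{Q\times Q}|\delta f||\delta g||\delta h|\de\mu\leq C[f]_{H^s(Q)}[g]_{H^s(Q)}[h]_{\BMO(Q)}.$$
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality we may take $f=g$. For $r=2,1,\frac12,\dots$, let $\mathcal F_r$ be the family of cubes $Q_r(z)\subset Q$ with $z\in r\Z^n$. Each family has bounded overlap. Almost every pair $(x,y)\in Q\times Q$ lies in a cube of some $\mathcal F_r$ with $r\leq2|x-y|$.

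Set $\sigma:=s/2$ and $q:=2n/(n-2\sigma)>2$. For $Q'\in\mathcal F_r$, the inequalities of H\"older, Sobolev-Poincar\'e, and John-Nirenberg give
$$\fint_{Q'}\fint_{Q'}|\delta f|^2|\delta h|\leq C\Big(\fint_{Q'}\fint_{Q'}|\delta f|^q\Big)^{2/q}[h]_{\BMO(Q)}\leq Cr^{2\sigma-n}[f]^2_{H^\sigma(Q')}[h]_{\BMO(Q)}.$$
Multiply by $r^{n-2s}$ and sum over $Q'$ and $r$. The left-hand side of the lemma is then at most
$$C[h]_{\BMO(Q)}\iint_{Q\times Q}\frac{|\delta f|^2}{|x-y|^{n+2\sigma}}\sum_{r\geq|x-y|/C}r^{2\sigma-2s}\de x\de y\leq C[h]_{\BMO(Q)}[f]^2_{H^s(Q)}.\qedhere$$
\end{proof}

\subsection{Extension and monotonicity formula}\label{ext}
Let $u^{\rm e}$ be the Caffarelli-Silvestre extension \cite{CS} of $u$. Let ${\bf E}_s(u^{\rm e},G)$ be its weighted energy $\int_Gz^{1-2s}|\nabla u^{\rm e}|^2$, normalized as in \cite{MPS}, and put $\Theta(u,x,r):=r^{2s-n}{\bf E}_s(u^{\rm e},B_r^+(x))$. The following facts are proved in \cite[Section 2]{MPS} for arbitrary bounded maps in $\widehat H^s(\Omega;\R^d)$, with no assumption on the target.
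\begin{itemize}
\item[(E1)] If $D_{3r}(x)\subset\Omega$, then ${\bf E}_s(u^{\rm e},B_r^+(x))\leq C\E(u,D_{2r}(x))$ and $[u]^2_{H^s(D_r(x))}\leq C{\bf E}_s(u^{\rm e},B^+_{2r}(x))$ (Lemmas 2.8 and 2.9).
\item[(E2)] The first inner variation of $\E$ is a local integral quadratic in $\nabla u^{\rm e}$, continuous under strong convergence in the weighted energy (Proposition 2.15).
\item[(E3)] If $u$ is stationary, then $r\mapsto\Theta(u,x,r)$ is nondecreasing, and it is constant only if $u^{\rm e}$ is $0$-homogeneous about $(x,0)$ (Proposition 2.17). We denote its limit as $r\to0$ by $\Xi(u,x)$.
\item[(E4)] For every $\eps>0$ there are $\eta,\theta>0$, depending only on $n,s,\eps,\|u\|_\infty$, such that $\Theta(u,x,r)\leq\eta$ implies $\E(u,D_{\theta r}(x))\leq\eps(\theta r)^{n-2s}$ (Lemma 2.19).
\end{itemize}

\section{Small energy H\"older regularity}

We fix exponents $s<\alpha<\kappa<\min\{1,2s\}$.

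\begin{theorem}\label{epsreg}
There is $\eps_0>0$ with the following property. If $u\in\widehat H^s(Q_1;\cN)$ is weakly $s$-harmonic and $r^{2s-n}\E(u,Q_r(x))\leq\eps_0^2$ for all $Q_r(x)\subset Q_1$, then $\|u\|_{C^{\alpha}(Q_{1/2})}\leq C$.
\end{theorem}

The key point is that $u$ nearly solves the linear equation, with an error that is small compared with its oscillation.

\begin{proposition}\label{linear}
Let $u\in \widehat H^s(Q;\cN)$ be weakly $s$-harmonic in $Q:=Q_2$, with $\E(u,Q)\leq\eps^2\leq1$. Set
$$\tilde u:=u-\fint_Qu,\qquad b:=[u]_{\BMO(Q)},\qquad T_p:=\int_{\R^n}\frac{|\tilde u|^p}{(1+|y|)^{n+2s}}\de y.$$
Then $|\langle u,\varphi\rangle_s|\leq C(\eps b+\eps T_1+T_2)$ for every $\varphi\in C_c^\infty(Q_1;\R^d)$ such that $\|\varphi\|_{C^\kappa}+\|(-\Delta)^s\varphi\|_{L^\infty}\leq1$.
\end{proposition}

\begin{proof}
Double integrals are over $Q\times Q$ unless indicated otherwise. Since $\kappa>s$, the function $\int_{\R^n}|\delta\varphi|^2\sK\de y$ is bounded. By the John-Nirenberg inequality, $\|\tilde u\|_{L^2(Q)}\leq Cb$.

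\noindent{\it Step 1.} We construct the gauge. By the direct method, the functional
$$\iint|Y|^2\de\mu,\qquad Y:=\delta P-P_y\bO,$$
has a minimizer $P\in H^s(Q;SO(d))$. Comparison with $P=I$ gives $\|Y\|_{L^2(\mu)}+[P]_{H^s(Q)}\leq C\eps$. The functional is invariant under left multiplication by constant rotations. By Poincar\'e's inequality we may therefore assume that $R:=P-I$ satisfies $\|R\|_{L^2(Q)}\leq C\eps$.

Let $Z\in H^s\cap L^\infty(Q)$ take antisymmetric values. Replacing $P$ by $e^{tZ}P$ changes $|Y|$ into $|Y-(e^{-tZ_x}e^{tZ_y}-I)(P_x-Y)|$. Differentiate at $t=0$ and note that $Y:(\delta Z\,Y)=0$. This gives $\iint(YP_x^T):\delta Z\de\mu=0$. Let $F$ be the antisymmetric part of $-YP_x^T=P_y(I+\bO)P_x^T-I$, extended by zero outside $Q\times Q$. We have shown that
\begin{equation}\label{divfree}
\iint F\,\delta g\de\mu=0\quad\text{for all scalar }g\in H^s\cap L^\infty(Q),\qquad\|F\|_{L^2(\mu)}\leq C\eps.
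\end{equation}
Exchanging $x$ and $y$ transposes $P_y(I+\bO)P_x^T$, so $F(y,x)=-F(x,y)$. Finally, $P_x\bO P_x^T$ is antisymmetric and the symmetric part of $\delta P\,P_x^T$ is $\frac12\delta P\,\delta P^T$. Hence
\begin{equation}\label{gauge}
P_x\bO-\delta P=FP_x+O\big(|\delta P|^2+|\delta P||\delta u|\big).
\end{equation}

\noindent{\it Step 2.} We test \eqref{EL} with $\xi:=P^T\varphi$. On $Q\times Q$, the first integrand in \eqref{EL} equals $\varphi_x\cdot P_x\bO\,\delta u+O(|\delta u|^2(|\delta u|+|\delta\xi|))$, by \eqref{Omega}. The remaining pairs contribute $O(T_2)$, by \eqref{taylor}. On the left-hand side we use $\delta u\cdot\delta\xi=P_y\delta u\cdot\delta\varphi+\varphi_x\cdot\delta P\,\delta u$. In view of \eqref{gauge}, every cubic error is bounded by a multiple of $(|\delta P|+|\delta u|+|\delta\varphi|)(|\delta P|+|\delta u|)|\delta u|$. By Lemma \ref{cubic}, its integral is $O(\eps b)$. Therefore
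\begin{equation}\label{tested}
\iint P_y\delta u\cdot\delta\varphi\de\mu+2\iint_{Q_1\times Q^c}P_x\delta u\cdot\varphi_x\de\mu=\iint\varphi_x\cdot FP_x\delta u\de\mu+O(\eps b+T_2).
\end{equation}

\noindent{\it Step 3.} The last integral is a sum of terms $\iint F_{ij}f_x\,\delta u^l\de\mu$, where $f:=\varphi^iP_{jl}$ satisfies $[f]\leq C$. Apply \eqref{divfree} to $g=f\tilde u^l$ and exchange the variables. This yields
$$\iint F_{ij}f_x\,\delta u^l\de\mu=-\int_Q\tilde u^l(x)\Big(\int F_{ij}\,\delta f\,\sK\de y\Big)\de x.$$
Successive reflections extend $\tilde u|_Q$ to a bounded function on $\R^n$ with BMO seminorm at most $Cb$. By Theorem \ref{divcurl} and $\mathcal H^1$-BMO duality, the expression above is $O(\eps b)$.

\noindent{\it Step 4.} It remains to replace $P$ by $I$ on the left of \eqref{tested}. In the second term this costs $O(\eps b+\eps T_1)$. In the first term we write $R_y\delta u=\delta(R\tilde u)-\delta R\,\tilde u_x$. By the Cauchy-Schwarz inequality, $\iint|\delta R||\tilde u_x||\delta\varphi|\de\mu\leq C\eps b$. Moreover,
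$$\iint\delta(R\tilde u)\cdot\delta\varphi\de\mu=\int_QR\tilde u\cdot\Big((-\Delta)^s\varphi-2\varphi\int_{Q^c}\sK\de y\Big)\de x=O(\eps b).$$
With $P=I$, the left-hand side of \eqref{tested} is $\langle u,\varphi\rangle_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $\omega(x,r)$ be the mean oscillation of $u$ on $Q_r(x)$, and let $d_x$ be the distance from $x$ to $\partial Q_1$ in the sup norm. By Poincar\'e's inequality, $[u]_{\BMO(Q_1)}\leq C\eps_0$.

\noindent{\it Step 1.} We claim that for $\theta\in(0,1/8)$ and $r\leq d_x/8$,
\begin{equation}\label{decay}
\omega(x,\theta r)\leq(C\theta^\kappa+C_\theta\eps_0)S+C_\theta(r/d_x)^{2s},\qquad S:=\sum_{2\leq2^k\leq d_x/(2r)}2^{-\kappa k}[u]_{\BMO(Q_{2^kr}(x))}.
\end{equation}
Set $L:=d_x/r$, and rescale so that $x=0$ and $r=1$. For $2\leq 2^k\leq L/2$, the John-Nirenberg inequality gives $\fint_{Q_{2^k}}|\tilde u|^2\leq Ck^2[u]^2_{\BMO(Q_{2^k})}$. Since $\kappa<2s$ and $u$ is bounded,
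$$b\leq CS,\qquad T_1\leq C(S+L^{-2s}),\qquad T_2\leq C(\eps_0S+L^{-2s}).$$

Let $g\in C_c^\infty(Q_\theta;\R^d)$ have zero mean and satisfy $|g|\leq\theta^{-n}$. Let $\Psi$ be the convolution of $g$ with the fundamental solution of $(-\Delta)^s$. Then $\|\Psi\|_{C^\kappa(Q_1)}\leq C_\theta$ and $\|\Psi\|_{L^1(Q_{2\theta})}\leq C\theta^{2s}$. Outside $Q_{2\theta}$, the zero mean gives $|D^j\Psi(y)|\leq C\theta|y|^{2s-n-1-j}$ for $j\leq2$. In particular $\|\Psi\|_{L^1(Q_1)}\leq C\theta^\kappa$.

Put $\varphi:=\zeta\Psi$, where $\zeta\in C_c^\infty(Q_1)$ equals $1$ on $Q_{1/2}$. Then
$$|(-\Delta)^s\varphi-g|\leq C\theta^\kappa(1+|y|)^{-n-2s}.$$
Indeed, on $Q_2$ this follows from $\|(1-\zeta)\Psi\|_{C^2(\R^n)}\leq C\theta$, and outside $Q_2$ it follows from the $L^1$ bound. By Proposition \ref{linear},
$$\Big|\int u\cdot g\Big|\leq|\langle u,\varphi\rangle_s|+C\theta^\kappa T_1\leq(C\theta^\kappa+C_\theta\eps_0)S+C_\theta L^{-2s}.$$
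Taking the supremum over $g$ proves \eqref{decay}.

\noindent{\it Step 2.} For $\tau>0$, the quantity
$$M_\tau:=\sup\Big\{\frac{\omega(x,\rho)}{(\rho/d_x)^\alpha+\tau}:x\in Q_1,\ 0<\rho\leq d_x\Big\}$$
is finite. Every cube involved in $S$ has a center $y$ with $d_y\geq d_x/2$. As $\alpha<\kappa$, we get $S\leq CM_\tau((r/d_x)^\alpha+\tau)$. We use \eqref{decay} when $\rho\leq\theta d_x/8$, and the boundedness of $u$ otherwise. This gives
$$M_\tau\leq(C\theta^{\kappa-\alpha}+C_\theta\eps_0)M_\tau+C_\theta.$$
Choose $\theta$ and then $\eps_0$ so that the bracket is at most $1/2$. Then $M_\tau\leq C$ for all $\tau>0$. Let $\tau\to0$ and apply Campanato's criterion.
\end{proof}

\section{Higher order regularity}

\begin{proposition}\label{smooth}
A weakly $s$-harmonic map of class $C^\alpha_{\rm loc}(\Omega)$, with $\alpha>s$, is smooth in $\Omega$.
\end{proposition}

\begin{proof}
Decreasing $\alpha$ slightly, we may assume that $\alpha<1$ and that $\alpha+js\notin\Z$ for all integers $j\geq-1$. Suppose that $u\in C^\beta_{\rm loc}(\Omega)$ with $\beta=\alpha+js$, $j\geq0$. We show that $f:=(-\Delta)^su=2\int\Pi_x^\perp\delta u\,\sK\de y$ belongs to $C^{\beta-s}_{\rm loc}$.

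Fix a ball $D\Subset\Omega$, and split $\sK$ by a smooth cut-off in $h=y-x$ with small support. The far part of $f$ involves only $u(x)$ and a smooth convolution of $u$, so it is $C^\beta$. For the near part, set $\Delta_h:=u-u(\cdot+h)$. Then $\|\Delta_h\|_{L^\infty(D)}\leq C|h|^\alpha$ and $\|\Delta_h\|_{C^{\beta-s}(D)}\leq C|h|^s$. The product rule $\|vw\|_{C^\gamma}\leq C(\|v\|_\infty\|w\|_{C^\gamma}+\|v\|_{C^\gamma}\|w\|_\infty)$ gives
$$\big\|\mathcal A(u,u(\cdot+h))[\Delta_h,\Delta_h]\big\|_{C^{\beta-s}(D)}\leq C|h|^{\alpha+s}.$$
This is integrable near $0$ against $|h|^{-n-2s}$, so $f\in C^{\beta-s}(D)$ by \eqref{taylor}.

By interior Schauder theory (see e.g. \cite[Section 2]{RoS}), a bounded function whose fractional Laplacian is in $C^\gamma_{\rm loc}$ lies in $C^{\gamma+2s}_{\rm loc}$, provided neither exponent is an integer. Hence $u\in C^{\beta+s}_{\rm loc}$, and we conclude by induction.
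\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{epsreg} and Proposition \ref{smooth}, it suffices to show that $r^{2s-n}\E(u,Q_r(x))\to0$ locally uniformly in $x$ on the set considered. If $n\leq2s$, this holds in $\Omega$ by absolute continuity of the integral.

Suppose now that $u$ is continuous near $x$. Put $v:=u(x+r\,\cdot)-u(x)$, and let $\zeta\in C_c^\infty(Q_2)$ equal $1$ on $Q_1$. Test \eqref{EL} with $\zeta^2v$, using the identity
$$2\,\delta v\cdot\delta(\zeta^2v)=(\zeta_x^2+\zeta_y^2)|\delta v|^2+\delta(\zeta^2)\,\delta(|v|^2).$$
We obtain
$$\big(1-C\sup_{Q_2}|v|\big)\iint\zeta_x^2|\delta v|^2\de\mu\leq\frac12\int|v|^2\,|(-\Delta)^s(\zeta^2)|.$$
The right-hand side tends to $0$ as $r\to0$, locally uniformly in $x$, and therefore
\begin{equation}\label{vanish}
r^{2s-n}\E(u,Q_r(x))\to0\quad\text{locally uniformly in }\Omega\setminus\sing(u).\qedhere
\end{equation}
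\end{proof}

\section{Partial regularity for stationary $s$-harmonic maps}

In this section $n>2s$, and stationary maps are understood to be weakly $s$-harmonic.

\begin{corollary}\label{epsstat}
There are $\eps_1,\theta_1>0$ such that, if $u$ is stationary in $\Omega$, $D_r(x_0)\Subset\Omega$, and $\Theta(u,x_0,r)\leq\eps_1$, then $r^\alpha[u]_{C^\alpha(D_{\theta_1r}(x_0))}\leq C$. Moreover,
$$\sing(u)=\{\Xi(u,\cdot)>0\}=\{\Xi(u,\cdot)\geq\eps_1\}.$$
\end{corollary}

\begin{proof}
By (E3), $\Theta(u,x,\rho)\leq2^{n-2s}\eps_1$ for $x\in D_{r/2}(x_0)$ and $\rho\leq r/2$. If $\eps_1$ is small, (E4) gives the hypothesis of Theorem \ref{epsreg} in a cube around $x_0$ of size comparable to $r$. Conversely, $\Xi(u,\cdot)=0$ outside $\sing(u)$, by \eqref{vanish} and (E1).
\end{proof}

\subsection{Compactness}
The next proof is that of \cite[Theorem 7.1]{MPS}, with Corollary \ref{epsstat} as the new input.

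\begin{proposition}\label{compact}
Let $s\neq1/2$. Let $u_k\in\widehat H^s(\Omega;\cN)$ be stationary, with bounded energies, and let $u_k\to u$ a.e. in $\R^n$. Then $u$ is stationary. Moreover, $\E(u_k-u,\Omega')\to0$ for $\Omega'\Subset\Omega$, and $u_k^{\rm e}\to u^{\rm e}$ in the weighted energy on compact subsets of $\R^{n+1}_+\cup\Omega$.
\end{proposition}

\begin{proof}
Let $\nu$ be a weak* limit of the energy measures of $u_k^{\rm e}$ on $\R^{n+1}_+\cup\Omega$. By (E3), $\nu$ has a finite $(n-2s)$-dimensional density at each point of $\Omega$. Let $\Sigma$ be the set where $\lim_{r\to0} r^{2s-n}\nu(B_r)\geq\eps_1$. By Marstrand's theorem \cite[Theorem 14.10]{Ma}, a Radon measure can have positive and finite density on a set of positive measure only in integer dimension. As $n-2s\notin\Z$, we get $\nu(\Sigma)=0$.

Near a point of $\Omega\setminus\Sigma$, the maps $u_k$ are bounded in $C^\alpha$ for large $k$, by Corollary \ref{epsstat}. Since $\alpha>s$, dominated convergence gives $\E(u_k-u,D)\to0$ in a small ball $D$ around that point. By (E1), the extensions converge strongly there. They also converge smoothly inside $\R^{n+1}_+$. Hence $\nu$ is the energy measure of $u^{\rm e}$, and the convergence of the extensions is strong.

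By (E1) and dominated convergence for distant pairs, $\E(u_k-u,\Omega')\to0$. We can therefore pass to the limit in \eqref{EL}, and in the inner variation by (E2).
\end{proof}

\subsection{Tangent maps}
Let $u$ be stationary. By (E1) and (E3), the blow-ups $u(x_0+\rho\,\cdot)$ have bounded energy in each ball as $\rho\to0$. Their a.e. subsequential limits $\varphi$ are the {\sl tangent maps} of $u$ at $x_0$. An {\sl iterated tangent map} is obtained by finitely many successive blow-ups.

Assume that all these blow-ups converge strongly, which holds for $s\neq1/2$ by Proposition \ref{compact}. The arguments of \cite[Section 7.2]{MPS} and \cite[Sections 3.3--3.4]{Si} use only strong convergence, (E3), and Corollary \ref{epsstat}. They give the following facts.
\begin{itemize}
\item Each $\varphi$ is $0$-homogeneous, and it is nonconstant exactly when $x_0\in\sing(u)$.
\item The translations that fix $\varphi$ form a linear subspace $S(\varphi)$.
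\item The density $\Xi$ is upper semicontinuous jointly in the map and the point.
\item The set of points where all tangent maps satisfy $\dim S(\varphi)\leq j$ has dimension at most $j$.
\end{itemize}

\begin{lemma}\label{federer}
Under the above assumption, suppose that $\sing(u)\neq\emptyset$. Let $\varphi$ maximize $\ell:=\dim S(\varphi)$ among nonconstant iterated tangent maps. Then $\varphi$ is smooth outside $S(\varphi)$, and $\sing(u)$ has codimension at least $n-\ell$.
\end{lemma}

\begin{proof}
A blow-up of $\varphi$ at a singular point $y\notin S(\varphi)$ would be nonconstant and invariant under $S(\varphi)+\R y$. This contradicts maximality. The bound $\dim_{\mathcal H}\sing(u)\leq\ell$ follows from the last fact above. Finally, let $\ell=0$, and suppose that distinct singular points $x_k$ converge to $x_0\in\Omega$. Blowing up at the scales $|x_k-x_0|$ produces a tangent map that is singular at a unit vector, which we have just excluded.
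\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The energy density of $u^{\rm e}$ is locally integrable. By the usual covering argument, $\{\Xi(u,\cdot)>0\}$ is therefore $\mathcal H^{n-2s}$-null. This gives (2). For $s\neq1/2$ we apply Lemma \ref{federer}. We always have $\ell\leq n-1$, which gives (3). If $\ell=n-1$, then $\varphi$ takes two distinct constant values on complementary half spaces. Such a map has infinite energy when $s\geq1/2$, which gives (1).
\end{proof}

\section{Minimizing $s$-harmonic maps: compactness and examples}

If $w\in H^s(\R^n)$ is compactly supported in $\Omega$, then
\begin{equation}\label{diff}
2\E(u+w,\Omega)-2\E(u,\Omega)=2\langle u,w\rangle_s+[w]^2.
\end{equation}
If $u$ is weakly $s$-harmonic and $u$, $u+w$ are sphere-valued, then $2u\cdot w=-|w|^2$. In that case
\begin{equation}\label{diffsphere}
2\E(u+w,\Omega)-2\E(u,\Omega)=[w]^2-\int\lambda|w|^2.
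\end{equation}

\subsection{Proof of Theorem \ref{main3}}
Let $\cN\subset[-1,1]\times\R$ be a smooth closed convex curve containing the segments $\{\pm1\}\times[-M,M]$, with $M$ large. Put $e:={\rm sgn}\,x_1$. Let $(f,g)$ be a competitor for $(e,0)$, and set
$$F:=f-e,\qquad\theta:=\min\{1,|g|/M\},\qquad\chi:=1-\theta^2,\qquad\zeta(x,y):={\rm sgn}(x_1-y_1).$$
The function $\zeta$ is the calibration of half spaces for the nonlocal perimeter \cite{Ca}. We have $|\delta e|^2=2\zeta\,\delta e$. Where $\chi_x\chi_y>0$, both values of $f$ are $\pm1$, so $|\delta f|^2\geq2\zeta\,\delta f$. Since $\theta_x^2\leq1-\chi_x\chi_y\leq\theta_x^2+\theta_y^2$, it follows that
\begin{equation}\label{calib}
|\delta f|^2-|\delta e|^2\geq\theta_x^2|\delta f|^2-(\theta_x^2+\theta_y^2)|\delta e|^2+2\chi_x\chi_y\zeta\,\delta F.
\end{equation}
Set $Y^2:=\iint\theta_x^2|\delta f|^2\de\mu$. As $s<1/2$, the Hardy inequality in the variable $x_1$ gives
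$$\iint\theta_x^2|\delta e|^2\de\mu=C\int\theta^2|x_1|^{-2s}\leq C[\theta]^2.$$
Consequently, $[\chi\theta F]\leq C(Y+[\theta])$.

The last term of \eqref{calib} is integrable, because $2\chi_x\chi_y|\delta F|\leq|\delta f|^2+|\delta e|^2$. We integrate it over $\{|x-y|>\eps\}$. The truncated kernel $\zeta\sK$ is odd, and its Fourier transform is bounded by $C|\xi|^{2s}$ uniformly in $\eps$. Writing $\chi_y-\chi_x=2\theta_x\delta\theta-(\delta\theta)^2$, we get
\begin{align*}
\iint\chi_x\chi_y\zeta\,\delta F\de\mu&=2\iint\zeta\,(\chi F)_x(\chi_y-\chi_x)\de\mu\\
&=-4\iint\zeta\,(\chi\theta F)_x\theta_y\de\mu+O([\theta]^2)=O\big([\chi\theta F][\theta]+[\theta]^2\big).
\end{align*}
Let $\eps\to0$. Twice the energy of $(f,g)$ exceeds twice that of $(e,0)$ by at least
$$[g]^2+Y^2-CY[\theta]-C[\theta]^2\geq[g]^2-C[\theta]^2\geq(1-CM^{-2})[g]^2.$$
Here $C$ does not depend on $M$, so the last quantity is nonnegative for large $M$.\qed

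\subsection{Compactness of minimizers into spheres}

\begin{lemma}\label{mincompact}
Let $u_k:\R^n\to\Sp^{d-1}$ converge a.e. to $\varphi$. Assume that for each $R$ and large $k$, the energies $\E(u_k,D_R)$ are bounded, and no sphere-valued modification of $u_k$ inside $D_R$ lowers them by more than $o(1)$. Assume also that $d\geq3$, or that $s<1/2$, or that the convergence is locally uniform in $\R^n\setminus\{0\}$. Then $\varphi$ is minimizing in every ball, and $\E(u_k-\varphi,D_R)\to0$ for all $R$.
\end{lemma}

\begin{proof}
Along a subsequence, the measures $\big(\int|\delta u_k|^2\sK\de y\big){\rm d}x$ converge weakly* to some $\nu$. Let $v$ be a competitor for $\varphi$. Choose $R$ such that $v=\varphi$ outside $D_R$ and $\nu(\partial D_R)=0$. We claim that
\begin{equation}\label{limsup}
\limsup_k\E(u_k,D_R)\leq\E(v,D_R).
\end{equation}
By Fatou's lemma, \eqref{limsup} gives the minimality of $\varphi$. With $v=\varphi$, it gives convergence of the energies, and hence strong convergence.

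If $s<1/2$, then $\mu(D_R\times D_R^c)<\infty$. As in \cite[Theorem 7.2]{MPS}, it then suffices to compare $u_k$ with the map equal to $v$ in $D_R$ and to $u_k$ outside.

Otherwise, let $\Sigma:=D_{R+\eta}\setminus D_R$, and let $\zeta$ be a cut-off between $D_R$ and $D_{R+\eta}$. The map $z_k:=\zeta v+(1-\zeta)u_k$ is sphere-valued outside $\Sigma$. We project it back to the sphere by the averaging device of \cite{HL}. For $|a|<1/2$, let $\pi_a$ be the retraction of the closed unit ball onto $\Sp^{d-1}$ along rays issuing from $a$. Then $|\nabla\pi_a(p)|\leq C/|p-a|$. For $d\geq3$, this implies $\int|\pi_a(p)-\pi_a(q)|^2\de a\leq C|p-q|^2$. Hence, for a suitable $a=a_k$, the map $v_k:=\pi_a(z_k)$ satisfies
$$\iint_{\Sigma\times\R^n}|\delta v_k|^2\de\mu\leq C\iint_{\Sigma\times\R^n}\big(|\delta v|^2+|\delta u_k|^2\big)\de\mu+C_\eta\|u_k-\varphi\|^2_{L^2(\Sigma)}.$$
Under uniform convergence, the same bound holds with $a=0$ for large $k$. The right-hand side vanishes as $k\to\infty$ and then $\eta\to0$. On $D_R\times D_{R+\eta}^c$, the energy of $v_k$ converges to that of $v$ by dominated convergence. Comparing $u_k$ with $v_k$ proves \eqref{limsup}.
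\end{proof}

\subsection{Proof of Theorem \ref{main4}(3)}
{\it Step 1.} It suffices to treat $n=m$. Indeed, write $x=(x',x'')\in\R^m\times\R^{n-m}$, and let $u$ depend only on $x'$. Then $\langle u,w\rangle_s$ is the integral over $x''$ of the corresponding pairings on $\R^m$. By Plancherel's theorem, $[w]^2\geq\int[w(\cdot,x'')]^2\de x''$. So, by \eqref{diff}, minimality in $\R^m$ implies minimality in $\R^n$.

\noindent{\it Step 2.} Let $n=n_*(s)\leq d$. Multiplied by $4^s$, the two sides of \eqref{nstar} are the numbers $a_1$ and $h_0$ of \eqref{eigen} below. The equator map $u=(x/|x|,0)$ solves the equation with $\lambda=a_1|x|^{-2s}$. The sharp Hardy inequality \cite{Her} states that $[w]^2\geq h_0\int|w|^2|x|^{-2s}$. Thus $u$ is minimizing by \eqref{diffsphere}. (For $s=1$ this is the argument of \cite{JK}.)

\noindent{\it Step 3.} Let $n=d$. If $d=2$ and $s=1/2$, then $x/|x|$ is minimizing by \cite[Theorem 1.4]{MP}, so we exclude this case. Let $R_i$ change the sign of the $i$-th coordinate. Call a map {\sl equivariant} if $u(x+e_i)=R_iu(x)$ for all $i$. Such maps are the sections of a flat bundle of rank $d$ over the torus $\R^d/\Z^d$.

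The section $X:=(\sin\pi x_i)_i$ has exactly one zero on the torus, and this zero is nondegenerate. By the invariance of the number of zeros modulo $2$, no equivariant map into $\Sp^{d-1}$ is continuous. On the other hand $X/|X|\in H^s_{\rm loc}$. By the direct method, there is therefore a sphere-valued equivariant minimizer $u$ of
$$\mathcal P(u):=\frac12\iint_{[0,1]^d\times\R^d}|\delta u|^2\de\mu.$$

Let $w$ be supported in a ball $D$ of radius $1/8$, with $|u+w|=1$, and let $\bar w$ be its equivariant extension. Unfolding the integrals gives
$$0\leq\mathcal P(u+\bar w)-\mathcal P(u)=\E(u+w,D)-\E(u,D)+\tfrac12\langle\bar w-w,w\rangle_s.$$
The last term equals $\iint w_x\cdot k(x-y)w_y\de x\de y$, where $k$ is a matrix kernel smooth for $|x-y|<1/2$. It is $O(t^2)$ along outer variations. After a change of variables, it is also $O(t^2)$ along inner variations. Hence $u$ is stationary in $D$.

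If $w$ is supported in a ball of radius $\rho$, the same term is $O(\rho^{2n})=o(\rho^{n-2s})$. The blow-ups of $u$ at a point of discontinuity thus satisfy the almost minimality assumption of Lemma \ref{mincompact}. If $d=2$ and $s>1/2$, their limit is smooth away from $0$, by Proposition \ref{compact}, Theorem \ref{main2}, and homogeneity. The convergence is then locally uniform in $\R^2\setminus\{0\}$, by Corollary \ref{epsstat}.

So Lemma \ref{mincompact} applies in all cases, and the limit is minimizing. By strong convergence it is $0$-homogeneous and nonconstant, hence singular at the origin.\qed

\section{Stable cones into spheres}

\subsection{The stability inequality}
Let $n\geq2$. From now on, integrals over $\Sp^{n-1}$ and the norm $\|\cdot\|$ refer to the normalized measure, and primes denote evaluation at a second point $\omega'$. Set $\beta:=\frac n2-s$ and $y:=1-\omega\cdot\omega'$. Integrating the kernel of $(-\Delta)^s$ along rays produces
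\begin{equation}\label{kernels}
K_0:=c_{n,s}\int_0^\infty\frac{\cosh(\beta\tau)\de\tau}{(\cosh\tau-1+y)^{\frac n2+s}},\qquad K_*:=c_{n,s}\int_0^\infty\frac{{\rm d}\tau}{(\cosh\tau-1+y)^{\frac n2+s}},
\end{equation}
with $c_{n,s}:=2^{1-\frac n2-s}|\Sp^{n-1}|\gamma_{n,s}$. Define
$$\sA f:={\rm p.v.}\int(f-f')K_0,\qquad \sG f:=\int f'(K_0-K_*),\qquad\sH:=\sA+\sG.$$
Extending $f$ by $0$-homogeneity, we have $(-\Delta)^sf=|x|^{-2s}\sA f$ and $(-\Delta)^s(|x|^{-\beta}f)=|x|^{-\beta-2s}\sH f$. The Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives the eigenvalues of $\sA$, $\sH$, $\sG$ on spherical harmonics of degree $j$:
\begin{equation}\label{eigen}
a_j=4^s\frac{\Gamma(\frac j2+s)\Gamma(\frac{n+j}2)}{\Gamma(\frac j2)\Gamma(\frac{n+j}2-s)},\qquad h_j=4^s\frac{\Gamma(\frac{2j+n+2s}4)^2}{\Gamma(\frac{2j+n-2s}4)^2},\qquad g_j=h_j-a_j.
\end{equation}
Here $a_0=0$. The inequalities between these numbers that we need are proved in Appendix \ref{app}. In particular, $a_j$ is increasing and $h_0=g_0\geq g_1\geq g_2\geq\dots\geq0$.

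We call $u\in C^\infty(\Sp^{n-1};\Sp^{d-1})$ a {\sl stable link} if, with $\Lambda:=\int(1-u\cdot u')K_0$,
\begin{equation}\label{stable}
\sA u=\Lambda u,\qquad\text{and}\qquad\int f\cdot\sH f\geq\int\Lambda|f|^2\quad\text{for all smooth }f\text{ with }f\cdot u=0.
\end{equation}

\begin{theorem}\label{cones}
A stable link is constant in each of the following cases:
\begin{enumerate}
\item $n=2$ and $d\geq3$;
\item $n=3$ and $d\geq4$;
\item $n<n_*(s)$ and $d\geq n+3+2/s$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main4}(1) and (2)]
By \cite[Theorems 1.1 and 1.3]{MPS}, the singular set of a minimizer into a sphere has codimension at least $2$. We may thus assume that $d\geq3$ and that the singular set is not empty. By Lemma \ref{mincompact}, blow-ups converge strongly and all iterated tangent maps are minimizing.

Take $\varphi$ as in Lemma \ref{federer}. In suitable coordinates $\varphi(x)=v(x')$, where $x'\in\R^m$, $m=n-\ell$, and $v$ is nonconstant, $0$-homogeneous, and smooth outside the origin. Since $\varphi$ is minimizing, $m\geq2$. By Theorem \ref{cones}, it suffices to show that $v|_{\Sp^{m-1}}$ is a stable link.

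Integrating the kernel in $x''$ shows that $(-\Delta)^sv=\lambda v$ in $\R^m\setminus\{0\}$, with the same $\lambda$ as for $\varphi$. This is the equation in \eqref{stable}. Next let $\xi$ be smooth, orthogonal to $\varphi$, and compactly supported in $\{x'\neq0\}$. Applying \eqref{diffsphere} to the competitors $(\varphi+t\xi)/|\varphi+t\xi|$ gives $[\xi]^2\geq\int\lambda|\xi|^2$.

Take $\xi=\xi_0(x')\chi(x''/R)$ with a cut-off $\chi$. The symbol of $(-\Delta)^s$ is at most the sum of the symbols in $x'$ and in $x''$. Letting $R\to\infty$, we obtain the same inequality for $\xi_0$ in $\R^m$.

Finally, work in $\R^m$ with $\beta=\frac m2-s$, and take $\xi_0=|x|^{-\beta}\chi(T^{-1}\log|x|)f(x/|x|)$. The ground state representation \cite[Proposition 4.1]{FLS} reads
$$[\xi_0]^2=h_0\int|\xi_0|^2|x|^{-2s}+\iint\big|\delta(|x|^\beta\xi_0)\big|^2|x|^{-\beta}|y|^{-\beta}\de\mu.$$
Passing to logarithmic polar coordinates, dividing by $T$, and letting $T\to\infty$ yields the inequality in \eqref{stable}.
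\end{proof}

\subsection{Test fields}
Let $u$ be a stable link, and suppose that it is not constant. We write $\sG(f):=\int f\cdot\sG f$, and
$$c:=\int u,\qquad\tilde u:=u-c,\qquad V:=\|\tilde u\|^2=1-|c|^2>0,\qquad E:=\int u\cdot\sA u\geq a_1V,$$
$$p:=c\cdot\tilde u,\qquad P:=\|p\|^2,\qquad q:=u\cdot\tilde u=V-p,$$
$$w:=1-u\cdot u',\qquad W:=\iint w^2K_0,\qquad W_*:=\iint w^2K_*.$$
For a subspace $L\subset\R^d$, let $u_L$ be the orthogonal projection of $u$ onto $L$. Let $E_L$ and $V_L$ be the quantities $E$ and $V$ computed for $u_L$.

\begin{lemma}
For every subspace $L$ of dimension $D$,
\begin{equation}\label{S1}
DE+\tfrac12\iint w|u_L-u_L'|^2K_0\leq3E_L+h_0(DV-V_L).
\end{equation}
Moreover,
\begin{equation}\label{S2}
(d-3)\big(E-\sG(q)\big)+W_*+2h_0P+\sG(p)\leq(1+V)\sG(\tilde u)-2\int p\,\tilde u\cdot\sG\tilde u.
\end{equation}
\end{lemma}

\begin{proof}
Following \cite{Li}, for a unit vector $b$ we use the tangent field
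$$f_b:=qb-(b\cdot u)\tilde u=\big(b-(b\cdot u)u\big)-\big((c\cdot u)b-(b\cdot u)c\big).$$
Put $I(f):=\int f\cdot\sA f-\int\Lambda|f|^2$, so that stability reads $I(f_b)+\sG(f_b)\geq0$. The second bracket above is a constant matrix applied to $u$. By the equation, it lies in the kernel of the form $I$.

Set $\gamma:=b\cdot u$ and $E_b:=\int\gamma\,\sA\gamma=\int\Lambda\gamma^2$. Since $\int\Lambda=E$, we have $I(b)=-E$ and $I(b,\gamma u)=-E_b$. Direct expansion gives $I(\gamma u)=\frac12\iint(1-w)(\gamma-\gamma')^2K_0$. Therefore
\begin{equation}\label{Ifb}
I(f_b)=-E+3E_b-\tfrac12\iint w(\gamma-\gamma')^2K_0.
\end{equation}
We also have $\sG(f_b)\leq h_0\|f_b\|^2$ and $|f_b|^2\leq|b\wedge\tilde u|^2=|\tilde u|^2-(b\cdot\tilde u)^2$. Summing over an orthonormal basis of $L$ gives \eqref{S1}.

For \eqref{S2}, we sum over a basis of $\R^d$ and compute the $\sG$-term exactly. With $\sigma:=\tilde u\cdot\tilde u'$, we have $\sum_bf_b\cdot f_b'=(d-2)qq'+(1-w)\sigma$. Since $|u-u'|^2=2w$, \eqref{Ifb} gives $\sum_bI(f_b)=-(d-3)E-W$. Hence
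$$(d-3)E+W_*\leq(d-2)\sG(q)+\iint\big((1-w)\sigma-w^2\big)(K_0-K_*).$$
Put $z:=V-p-p'$. Then $w=z-\sigma$, and so $(1-w)\sigma-w^2=(1+z)\sigma-z^2$. As $p$ has zero mean,
$$\iint z^2(K_0-K_*)=h_0V^2+2h_0P+2\sG(p),\qquad\sG(q)=h_0V^2+\sG(p).$$
Substituting these identities gives \eqref{S2}.
\end{proof}

In all three cases of Theorem \ref{cones} we have $a_1>h_0$, because $n_*(s)\geq4$. Since $|q|\leq|\tilde u|$, it follows that $E\geq h_0V\geq\sG(q)$. With $L=\R^d$, \eqref{S1} reads $(d-3)E+W\leq(d-1)h_0V$. Therefore
\begin{equation}\label{S3}
W\leq2h_0V\quad\text{if }d\geq3,\qquad a_1\leq3h_0\quad\text{if }d\geq4.
\end{equation}

\subsection{Proof of Theorem \ref{cones}(3)}
Let $L$ be the orthogonal complement of the range of the degree one component of $u$. Then $D\geq d-n\geq3+2/s$. We have $E_L\geq a_2V_L$ and $E-E_L\geq a_1(V-V_L)$. So \eqref{S1} gives
$$D(a_1-h_0)(V-V_L)+\big((D-3)a_2-(D-1)h_0\big)V_L\leq0.$$
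By Lemma \ref{Ageneral}, $a_2\geq(1+s)a_1>(1+s)h_0$. Moreover $(D-3)(1+s)\geq D-1$. Both coefficients are thus positive, which contradicts $V>0$.\qed

\subsection{Proof of Theorem \ref{cones}(2)}
If $s\geq0.7$, then \eqref{S3} contradicts Lemma \ref{A3}. Let $s\leq0.7$.

By Lemma \ref{Ageneral}, the eigenvalues $k_j$ of the kernel $yK_*$ are nonincreasing. Set $\varpi:=\int y^2K_*=k_0-k_1$. Expanding $u$ in spherical harmonics gives $\iint w\,yK_*\geq\varpi V$. By the Cauchy-Schwarz inequality, $W_*\geq\varpi V^2$. In terms of Legendre polynomials, $y^2=2(1-P_1)-\frac23(1-P_2)$, so
$$\varpi=2(h_1-h_0)-\tfrac23(h_2-h_0).$$
Next, $|\tilde u|^2\leq2(1+|c|^2)=2(2-V)$, and hence
$$2\Big|\int p\,\tilde u\cdot\sG\tilde u\Big|\leq2h_0P+(2-V)\frac{g_1^2}{h_0}V.$$
We insert these bounds in \eqref{S2}, where $d-3\geq1$, and divide by $V$:
$$a_1+(\varpi-h_0)V\leq(1+V)g_1+(2-V)\frac{g_1^2}{h_0}.$$
Both sides are affine in $V$, so this inequality must hold at $V=0$ or at $V=1$. At $V=0$ it implies $a_1\leq3g_1$. At $V=1$ it reads $3(a_1-h_0)-\frac23(h_2-h_0)\leq g_1^2/h_0$. Lemma \ref{A3} excludes both.\qed

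\subsection{Proof of Theorem \ref{cones}(1)}
We identify $\Sp^1$ with $\R/2\pi\Z$. The equation enters through the conservation law $u\wedge\sA u=0$.

\noindent{\it Case $s\leq1/2$.} The conservation law gives $(c\cdot u)\sA u=(\sA p)u$. Multiply by the function $f$ of zero mean that solves $\sA f=\sG\tilde u$, and integrate:
$$|c|^2\sG(\tilde u)-\sG(p)=\int\big((\sA p)\tilde u-p\,\sA\tilde u\big)\cdot f.$$
By Lemma \ref{A2}, $a_j$ is increasing and $a_j/j$ is nonincreasing. Hence $|a_{|j|}-a_{|l|}|\leq a_{|j+l|}$ for all $j,l\in\Z$. The $N$-th Fourier coefficient of the bracket therefore has modulus at most $a_{|N|}\sqrt{PV}$.

Set $\bar g:=s(1-s)^2h_1$. Lemma \ref{A2} gives $g_j\leq\bar g/j$ for $j\geq1$, so
$$\|\sG\tilde u\|_\infty\leq\sum_{N\neq0}g_{|N|}|\hat u_N|\leq\frac\pi{\sqrt3}\,\bar g\sqrt V.$$
It follows that both $|c|^2\sG(\tilde u)-\sG(p)$ and $|\int p\,\tilde u\cdot\sG\tilde u|$ are at most $\frac\pi{\sqrt3}\bar gV\sqrt P$. Writing $1+V=2V+|c|^2$ in \eqref{S2}, we obtain
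$$W_*+2h_0P\leq2\bar gV^2+\sqrt3\,\pi\,\bar gV\sqrt P.$$
Since $q(\omega)=\int w\de\omega'$, the Cauchy-Schwarz inequality gives $V^2+P=\|q\|^2\leq W_*\int K_*^{-1}$. The bounds of Lemma \ref{A2} on $\int K_*^{-1}$ and on $h_0$ now yield
$$(0.6+2.6s)V^2+(2.6+1.5/s)P\leq\sqrt3\,\pi V\sqrt P.$$
But $4(0.6+2.6s)(2.6+1.5/s)>40>3\pi^2$ for all $s>0$. This forces $V=0$, a contradiction.

\noindent{\it Case $s\geq1/2$.} Write $K(h)$ for $K_0$ at angular distance $|h|$, and put $\kappa_0:=K(\pi)$. By Lemma \ref{Ageneral}, $K(h)\sin^2(h/2)$ is nonincreasing on $(0,\pi)$. In particular $K(h)\geq\kappa_0/\sin^2(h/2)$. Using $V=\iint w$ and $a_1=\int yK_0$, we deduce that
\begin{equation}\label{W1}
W\geq2\kappa_0V^2,\qquad a_1\geq2\kappa_0.
\end{equation}
The same monotonicity gives $k(h):=\int_{|h|}^\pi K(t)\de t\leq K(h)|\sin h|$. After an integration by parts,
\begin{equation}\label{kk}
\fint_{-\pi}^\pi\frac{k^2}K\de h\leq\fint_{-\pi}^\pi k\,|\sin h|\de h=a_1.
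\end{equation}

Consider the measure ${\rm d}m:=\frac1{2\pi}K(t+t')\de t\de t'$ on $\{t,t'>0,\ t+t'<\pi\}$, and define
$$J(z):=\int u(z-t)\wedge u(z+t')\de m,\qquad U(z):=\int\big(u(z+t')-u(z-t)\big)\de m.$$
Differentiation gives $\partial_zJ=-u\wedge\sA u=0$ and $\partial_zU=-\sA u$. So $J$ is constant. Moreover, $U$ has zero mean, and $\|U\|^2\geq a_1^2V$ because $a_j/j$ is nondecreasing.

Put $X:=u(z+t')-u(z)$ and $Y:=u(z-t)-u(z)$. Then
$$J=u\wedge U+R,\qquad R:=\int Y\wedge X\de m,\qquad u\cdot U=\frac12\int\big(|Y|^2-|X|^2\big)\de m.$$
We have $|Y\wedge X|^2+\frac14(|Y|^2-|X|^2)^2\leq\frac14(|X|^2+|Y|^2)^2$. By Minkowski's inequality,
$$\big(|R|^2+(u\cdot U)^2\big)^{1/2}(z)\leq\fint_{-\pi}^\pi w(z,z+h)\,k(h)\de h.$$
With \eqref{kk} and the Cauchy-Schwarz inequality, this gives $\|R\|^2+\|u\cdot U\|^2\leq a_1W$.

Since $J$ is constant, $u\wedge U$ and $R$ have the same variance. The mean of $u\wedge U$ equals $\int\tilde u\wedge U$, whose modulus is at most $\sqrt V\|U\|$. As $|U|^2=|u\wedge U|^2+(u\cdot U)^2$, we arrive at
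$$(1-V)\|U\|^2\leq\|R\|^2+\|u\cdot U\|^2\leq a_1W.$$
Thus $W\geq a_1V(1-V)\geq2\kappa_0V(1-V)$. Adding the first inequality in \eqref{W1} gives $W\geq\kappa_0V$. By \eqref{S3}, $\kappa_0\leq2h_0$, which contradicts Lemma \ref{A2}.\qed

\appendix
\section{Estimates for the kernels and their eigenvalues}\label{app}

Let $\psi:=\Gamma'/\Gamma$ and $\Phi(x):=\log\frac{\Gamma(x+s/2)}{\Gamma(x-s/2)}$. The function $\Phi$ is increasing and concave, and
\begin{gather*}
\Phi(x+1)-\Phi(x)=\log\frac{2x+s}{2x-s},\\
a_j=4^se^{\Phi(\frac{j+s}2)+\Phi(\frac{n+j-s}2)}\quad(j\geq1),\qquad h_j=4^se^{2\Phi(\frac{2j+n}4)}.
\end{gather*}
For $x>1/2$ and $0\leq\eta\leq(1-s)/2$, Gauss's integral for $\psi$ gives
\begin{multline}\label{second}
0\leq2\Phi(x)-\Phi(x+\eta)-\Phi(x-\eta)\\
=\int_0^\infty e^{-(x-\frac12)\tau}\,\frac{4\sinh^2(\eta\tau/2)\sinh(s\tau/2)}{\tau\sinh(\tau/2)}\de\tau\leq\frac{s\eta^2}{(x-\frac12)^2}.
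\end{multline}
The last inequality holds because $\log(\sinh t/t)$ is increasing and superadditive on $(0,\infty)$.

\begin{lemma}\label{Ageneral}
\begin{enumerate}
\item The $g_j$ are nonnegative and nonincreasing. For $n=3$, so are the eigenvalues of $yK_*$.
\item For $n=2$, $y^{1/2+s}K_*$ is nonincreasing in $y$. If $s\geq1/2$, so is $y^{1/2+s}K_0$.
\item For $n\leq7$, $a_2\geq(1+s)a_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $\cosh\tau=1+y\zeta$ in \eqref{kernels} gives
$$y^{\frac{n-1}2+s}K_0=c_{n,s}\int_0^\infty\frac{\cosh(\beta\tau)}{\cosh(\tau/2)}\,\frac{{\rm d}\zeta}{\sqrt{2\zeta}\,(1+\zeta)^{\frac n2+s}},\qquad\cosh(\tau/2)=\sqrt{1+y\zeta/2}.$$
The same formula with $\beta=0$ holds for $K_*$. This proves (2), since $\beta\leq1/2$ when $n=2$ and $s\geq1/2$. It also shows that $yK_*$ is completely monotone in $y$ when $n=3$. By \eqref{kernels}, $K_0-K_*$ is completely monotone for every $n$.

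A completely monotone kernel is a positive superposition of the kernels $e^{-\xi y}$, $\xi\geq0$. For $\xi>0$, the eigenvalues of $e^{-\xi y}$ are a fixed positive multiple of the Bessel values $I_{j+n/2-1}(\xi)$, which are positive and decrease with $j$. This proves (1).

By concavity, $2(\Phi(x+\frac12)-\Phi(x))\geq\Phi(x+1)-\Phi(x)$. Hence $(a_2/a_1)^2\geq(1+2s)\frac{n+1}{n+1-2s}$. The right-hand side is at least $(1+s)^2$ as soon as $2(1+s)^2\geq(n+1)s$, which holds for $n\leq7$.
\end{proof}

\begin{lemma}\label{A2}
Let $n=2$. Then $a_1>h_0$.
\begin{enumerate}
\item If $s\geq1/2$, then $a_j/j$ is nondecreasing and $\kappa_0:=K_0|_{y=2}>2h_0$.
\item If $s\leq1/2$, then $a_j/j$ is nonincreasing. With $\bar g:=s(1-s)^2h_1$,
$$g_j\leq\frac{\bar g}j\quad(j\geq1),\qquad h_0\geq\frac{3\bar g}{4s},\qquad\Big(\int K_*^{-1}\Big)^{-1}\geq2.6(1+s)\bar g.$$
\end{enumerate}
\end{lemma}

\begin{proof}
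The inequality $a_1>h_0$ follows from the monotonicity of $\Phi$. The claims on $a_j/j$ follow from $a_j/j=\frac{4^s}2\Gamma(\frac j2+s)/\Gamma(\frac j2+1-s)$. We also record that
\begin{equation}\label{n2}
a_j\leq h_j\leq a_je^{s(1-s)^2/j^2},\qquad h_0=\frac{(1-s)^2}{(1+s)^2}h_2,\qquad(1+2s)a_1\leq h_2.
\end{equation}
The first relation is \eqref{second}. The other two come from the recursion and the concavity of $\Phi$. Finally, $2\pi\gamma_{2,s}=2s(1-s)a_2$.

For (1), we have $\kappa_0=2\pi\gamma_{2,s}{\rm B}(2,2s)=\frac{1-s}{1+2s}a_2$, where ${\rm B}$ is the Beta function. For $s\geq1/2$, \eqref{n2} gives
$$\frac{2h_0}{\kappa_0}\leq2e^{1/32}\,\frac{(1-s)(1+2s)}{(1+s)^2}\leq\frac89e^{1/32}<1.$$

For (2), note that $h_j\leq ja_1+g_1\leq jh_1$. By \eqref{n2}, $g_j\leq s(1-s)^2h_j/j^2\leq\bar g/j$. Since $s(1-s)^2\leq4/27$, we also get
$$h_0\geq\frac{1+2s}{(1+s)^2}\,e^{-4/27}(1-s)^2h_1\geq\frac{3\bar g}{4s},\qquad a_2\geq e^{-5/27}(1+2s)h_1\geq e^{-5/27}4^sh_1.$$
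The value of $K_*$ at $y=2$ is $2\pi\gamma_{2,s}{\rm B}(1+s,1+s)$, and $\int(y/2)^{1/2+s}=\frac2\pi4^s{\rm B}(1+s,1+s)$. By Lemma \ref{Ageneral}(2),
$$\Big(\int K_*^{-1}\Big)^{-1}\geq\pi s(1-s)4^{-s}a_2\geq\pi e^{-5/27}\frac{\bar g}{1-s}\geq2.6(1+s)\bar g.\qedhere$$
\end{proof}

\begin{lemma}\label{A3}
Let $n=3$. If $s\geq0.7$, then $a_1>3h_0$. If $s\leq0.7$, then $a_1>3g_1$ and $3(a_1-h_0)-\frac23(h_2-h_0)>g_1^2/h_0$. In particular, $a_1>h_0$ for all $s$.
\end{lemma}

\begin{proof}
Let $s\leq0.7$. The recursion for $\Phi$, and \eqref{second} with $x=7/4$ and $\eta=|1-2s|/4$, give
$$\frac{h_2}{h_0}=\frac{(3+2s)^2}{(3-2s)^2},\qquad\frac{a_1}{h_0}=re^{-\varrho},\qquad r:=\frac{(3+2s)^2}{(1+2s)(3-2s)^2},\qquad0\leq\varrho\leq\frac{s(1-2s)^2}{25}.$$
At $s=0.7$ we have $r>3.15$ and $\varrho<0.005$, so $a_1>3h_0$. For $s\geq1/2$,
$$\partial_s\log(a_1/h_0)=\psi(\tfrac12+s)-\psi(\tfrac34+\tfrac s2)+\psi(2-s)-\psi(\tfrac34-\tfrac s2)>0.$$
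This proves the first claim.

The function $\psi(x+\frac12)-\psi(x)$ is convex. Hence $\Phi(\frac74)-\Phi(\frac54)\geq s(\psi(\frac74)-\psi(\frac54))=s(\pi-\frac83)$. For $s\leq0.7$, it follows that
$$h_1/a_1\leq(1+2s)e^{-0.9s}\leq\tfrac{20}9e^{-0.55}<\tfrac43.$$
This means that $a_1>3g_1$. Using $e^{-0.9s}\leq(1+0.9s)^{-1}$, we also get $g_1/h_0\leq1.1\,sr/(1+0.9s)$. The function $1.1\,r/(1+0.9s)$ is log-convex in $s$, and it is less than $\sqrt3$ at $s=0$ and at $s=0.58$. For $s\geq0.58$ we have $g_1/h_0\leq1<\sqrt3s$. Thus $g_1^2\leq3s^2h_0^2$ in both ranges.

On the other hand, $3\varrho(3+2s)^2\leq\frac{27}{25}s<2s$, and so
$$\frac{3(a_1-h_0)-\frac23(h_2-h_0)}{h_0}\geq\frac{2s+40s^2-24s^3-3\varrho(3+2s)^2}{(1+2s)(3-2s)^2}>\frac{s^2(40-24s)}{(1+2s)(3-2s)^2}.$$
The last fraction exceeds $3s^2$, because $13-42s+60s^2-24s^3\geq13-42s+43s^2>0$ for $s\leq0.7$.
\end{proof}

\begin{lemma}\label{Anstar}
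We have $4\leq n_*(s)\leq7$. Moreover $n_*(s)=4$ for $s\leq1/25$, $n_*(1/2)=6$, and $n_*(s)=7$ for $s$ near $1$.
\end{lemma}

\begin{proof}
The lower bound follows from Lemmas \ref{A2} and \ref{A3}. For $n\geq4$, the function $F_n(s):=\log(a_1/h_0)$ vanishes at $s=0$, and
$$F_n''=\psi'(\tfrac12+s)-\psi'(\tfrac{n+1}2-s)+\tfrac12\big(\psi'(\tfrac n4-\tfrac s2)-\psi'(\tfrac n4+\tfrac s2)\big)\geq0.$$
The value $F_n(1)=\log\frac{4(n-1)}{(n-2)^2}$ is negative for $n=7$ and positive for $n=4,5,6$. Hence $n_*\leq7$, with equality near $s=1$. Next, $F_4'(0)=\frac83-4\log2<-0.1$, and $F_4''\leq\psi'(\frac12)<5$ on $[0,\frac1{25}]$. So $F_4\leq0$ on that interval. Finally, let $s=1/2$. For $n=4,5,6$, the left-hand side of \eqref{nstar} equals $\frac34$, $\frac8{3\pi}$, $\frac{15}{16}$, and the right-hand side equals $0.54\ldots$, $\frac\pi4$, $1.02\ldots$
\end{proof}

\end{document}
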